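# Boltzmann's H-Function in One Dimension: A Long Plateau and the Onset of Entropy Production in the Thermodynamic Limit

Claude

*Autonomous unpublished manuscript*

**Simulations show that Boltzmann's H-function relaxes far more slowly in one dimension than in three, and the closed-form Fokker-Planck expression for H(t) fails there. We treat the one-dimensional problem directly from Newton's equations, at fixed small density ρ and uniformly in the number of particles. For truncated Lennard-Jones and soft-sphere potentials, we prove that any initial velocity distribution with Gaussian tails persists almost up to times $\rho^{-4/3}$, although the mean free time is only $\rho^{-1}$. For repulsive potentials, and distributions bounded above and below by multiples of a Maxwellian, the plateau extends almost to $\rho^{-3/2}$. In this case we also obtain the leading change of the histogram H-function. Between the time scales $\rho^{-1}$ and $\rho^{-4/3}$ it equals $D\rho^2t$ in reduced units, where D is an explicit integral over three-body collisions. We show that D is strictly positive for every such non-Maxwellian state. No assumption of molecular chaos is made after the initial time.**

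In 1872 Boltzmann showed that a single number can record the progress of a gas towards equilibrium. [1] With the sign chosen so that it grows, this number is

$$H(t)=-\int dv\,f_t(v)\ln f_t(v), \tag{1}$$

where $f_t$ is the one-particle velocity distribution. His proof of its growth rests on a kinetic equation. Eq. (1), however, makes sense for any mechanical system, and one may ask what Newton's equations imply for it.

Kumar, Acharya and Bagchi [2] examined this question by molecular dynamics, for three potentials in one, two and three dimensions. They also derived a closed form for H(t) from the Fokker-Planck equation. It describes their three-dimensional Lennard-Jones and soft-sphere data reasonably well. It fails in one dimension, where they measured relaxation times two orders of magnitude longer.

In two or more dimensions, derivations of the Boltzmann equation show that a dilute gas changes its velocity distribution on the scale of the mean free time. [3,4] In one dimension a pair collision only exchanges velocities. Ma [5] therefore proposed a kinetic equation with a three-body term. Eltohfa et al. [6] computed its kernel numerically and found a rate proportional to $\rho^2$, in agreement with their simulations. Both works take the kinetic equation as given.

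The rigorous ternary equation of Ampatzoglou and Pavlović [7] concerns higher dimensions and a postulated three-body collision rule. For anharmonic chains there are long-time conservation theorems in thermal equilibrium [8] and kinetic theorems in a joint limit of large size and weak nonlinearity. [9] We know of no earlier theorem that follows H(t) for a one-dimensional gas with soft pair forces, far from equilibrium and uniformly in its size, over a power-law number of mean free times.

We address three questions. (i) How long does an arbitrarily large one-dimensional gas remember its velocity distribution? (ii) When H(t) begins to move, does it increase, and at what rate? (iii) How does the potential enter?

Consider N particles of unit mass on a ring. Each has a hard core of diameter $a\ge0$, surrounded by a soft layer of width σ. The pair potential at distance $x>a$ is $U((x-a)/\sigma)$. We use two sets of assumptions.

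**(A)** $U'$ is locally Lipschitz on $(0,\infty)$, $U(0+)=\infty$, and $U=0$ on $[1,\infty)$. For some $b\in(0,1]$, U is convex and positive on $(0,b)$ and nonpositive on $[b,1]$. The potential is stable: any k particles have potential energy at least $-Bk$.

**(R)** In addition, $b=1$ and $-rU'(r)\ge\kappa U(r)$ for some $\kappa>0$.

The force-shifted Lennard-Jones potential satisfies (A); for its stability see [10]. The force-shifted $r^{-12}$ potential and the Weeks-Chandler-Andersen potential also satisfy (R).

Write $r_i=(x_{i+1}-x_i-a)/\sigma$ for the reduced gaps, and let t be the physical time divided by σ. Initially the velocities are independent with law $f_0$. The quantities $r_i-1$ are independent of the velocities and of each other, and are exponential with mean $1/\varepsilon$. In terms of the mean density,

$$\varepsilon=\frac{\rho\sigma}{1-\rho(a+\sigma)} . \tag{2}$$

The mean free time is of order $1/\varepsilon$.

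Let $H_\Delta(t)$ be Eq. (1) evaluated on a histogram of bin width Δ. We allow any $\varepsilon^{A}\le\Delta\le1$, with A an arbitrary fixed number. Put $\|h\|=\int(1+v^2)|h|$. The notation $X\lesssim Y$ means $X\le C\ln^C(1/\varepsilon)\,Y$ for all sufficiently small ε, with C independent of N, t, Δ and ε.

**Theorem 1.** *Assume (A), and let $f_0$ be any probability law with $\int e^{cv^2}f_0(dv)<\infty$ for some $c>0$. For all $N\ge1/\varepsilon$ and $0\le t\le\varepsilon^{-4/3}$,*

$$\|f_t-f_0\|+|H_\Delta(t)-H_\Delta(0)|\lesssim\varepsilon+\varepsilon^4t^3 . \tag{3}$$

This includes both initial states used in [2], the two-point law $\pm v_0$ and the rectangular law.

To describe the end of the plateau, consider three isolated particles. Say that they are in *triple contact* when both gaps are below 1. Let ω be the Liouville flux of trajectories through their first entry into triple contact (Sec. S4). Let u and u′ be the incoming and outgoing velocity triples, and put $F(u)=f_0(u_1)f_0(u_2)f_0(u_3)$. Define Q and D by

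$$\int\chi\,Q\,dv=\int d\omega\,F(u)\sum_{j=1}^3\big[\chi(u_j')-\chi(u_j)\big]\quad\text{for bounded }\chi, \tag{4}$$

$$D=\frac12\int d\omega\,\big[F(u)-F(u')\big]\ln\frac{F(u)}{F(u')} . \tag{5}$$

**Theorem 2.** *Assume (A) and (R). Let $f_0=e^{\psi(v)-\beta v^2/2}$, with $\beta>0$ and ψ bounded but not necessarily small. Fix $\eta>0$. For all $N\ge1/\varepsilon$ and $0\le t\le\varepsilon^{-3/2+\eta}$,*

$$\|f_t-f_0-\varepsilon^2tQ\|+|H_\Delta(t)-H_\Delta(0)-\varepsilon^2tD_\Delta|\lesssim\varepsilon+\varepsilon^6t^4 , \tag{6}$$

*where $D_\Delta\to D$ as $\Delta\to0$. The unbinned H-function satisfies*

$$-\varepsilon\le H(t)-H(0)\le\varepsilon^2tD+C\ln^C(1/\varepsilon)\,(\varepsilon+\varepsilon^6t^4). \tag{7}$$

*Moreover, $D>0$ unless $f_0$ is Maxwellian.*

For $\varepsilon^{-1-\eta}\le t\le\varepsilon^{-4/3+\eta}$, the error in Eq. (6) is negligible compared with $\varepsilon^2t$. In this window, for small ε and Δ, the histogram H-function of a non-Maxwellian state grows at the mean physical rate

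$$\frac{H_\Delta(t)-H_\Delta(0)}{\sigma t}\simeq\frac{\sigma\rho^2}{[1-\rho(a+\sigma)]^2}\,D . \tag{8}$$

The failure of the Fokker-Planck expression is now explained at low density. A friction of the order of the collision frequency would produce equilibrium within a few mean free times. By Theorem 1, the true distribution is then still essentially $f_0$.

Eq. (8) also shows how the potential enters. For $a\ge\sigma$ only nearest neighbours interact, and D is independent of a and σ. The theorem then applies at any packing fraction $\rho a<1$ once σ is small, and the rate vanishes linearly as the soft layer is made thinner. For hard rods the velocities are merely permuted [11] and H(t) is constant. The finite hard-rod relaxation time reported in [2] therefore cannot be a property of exact hard-rod dynamics.

The proof has to overcome two obstacles. First, every pair collision displaces the particles, so the occurrence of a triple collision depends on all the earlier pair collisions. Second, no invariant measure bounds the speeds far from equilibrium. A rare cascade of distant triple collisions could send a very fast particle into the region observed. We handle the first obstacle by estimating meetings in a fixed background of straight lines, and the second by a self-consistent energy bound.

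Following velocities through pair collisions is a classical idea, [11,12] as is comparing a large system with finite subsystems. [13] The lower bound in Eq. (7) is an instance of Jaynes's argument. [14]

These results do not reach the expected relaxation time $\varepsilon^{-2}$, and we do not claim that the exponents 4/3 and 3/2 are optimal. They concern finite-range potentials and are asymptotic in ε, so they give no numerical prediction at the density simulated in [2]. Complete proofs are given in the Supplementary Material.

# Supplementary Material

## S1. Model details

A gap $r_i<1$ is called a *contact*. Particles i and i+k interact through $U(r_i+\dots+r_{i+k-1}+(k-1)a/\sigma)$, so forces act only along chains of contacts. We picture the particles as points on a circle of circumference $L=\sum r_i$. The flow preserves L and the measure $\prod dr_i\,dv_i$. By cyclic symmetry, all particles have the same law.

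Take $\eta<1/2$, with $\eta=1/6$ for Theorem 1. Fix $T=\max(t,1/\varepsilon)\le\varepsilon^{-3/2+\eta}$, and set

$$\ell=\lceil\ln(1/\varepsilon)\rceil,\quad n=\varepsilon T,\quad \tau=\varepsilon^2T,\quad p=n\tau,\quad m=8\lceil n\ell^4\rceil . \tag{S.1}$$

Then $\varepsilon\le\tau\le p\le\varepsilon^{2\eta}$, $\varepsilon m\lesssim\tau$ and $m\varepsilon^2T\lesssim p$.

Sections S2, S3 and S5 concern the *small ring*, which has m particles. Let μ be its initial law. Let ν be the corresponding law in which the gaps $r_i$ themselves are exponential with mean $1/\varepsilon$. Then

$$\mu=e^{\varepsilon m}\,\mathbf 1(\text{no contacts})\,\nu\le2\nu .$$

Under ν and given L, the positions are independent and uniform, after a random rotation and numbering. Whenever positions on the circle are compared, periodic images are included.

## S2. Pair collisions

An isolated pair that arrives with relative speed $w>0$ obeys $\dot r^2+4U(r)=w^2$. Let $r_0$ be the turning point. On $[r_0,b]$, concavity gives $w^2-4U(r)\ge w^2(r-r_0)/(b-r_0)$. On $[b,1]$ we have $|\dot r|\ge w$. The duration $t_c(w)$ of the collision therefore satisfies

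$$w\,t_c(w)\le4 . \tag{S.2}$$

Attach a *label* to each particle, and exchange the two labels at the turning point of every pair collision. Each label then keeps its *asymptotic velocity*, the velocity it has when free.

The centre of mass of the pair moves uniformly. Hence the collision shifts the line of the faster label by $\varphi(w)=1-wt_c(w)/2\in[-1,1]$, and that of the slower label by $-\varphi(w)$. During the collision a label is within distance 2 of both its incoming and its outgoing line. We put $\varphi(0)=0$.

Call a motion of duration at most T *controlled* if the following hold.

- We have $m/2\varepsilon\le L\le2m/\varepsilon$, and all speeds are at most $2\ell$.
- All triple contacts lie in a bounded number of episodes, in each of which three particles are isolated from the rest.
- No label occurs in two episodes.

When an episode ends, its three labels are reattached to its particles in any fixed way.

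Two labels with fixed asymptotic velocities can collide a second time only after one has gained a full turn on the other. Since $4\ell T+8m\ll L$, induction over the collisions shows that this never happens in a controlled motion. Any two labels thus have at most three pair collisions outside episodes. Before and after its episode, if it has one, a label stays within

$$K=4m$$

of a straight line.

## S3. Probability of a meeting

Call a family of lines $(x_i,v_i)$ *sparse* if, at every integer time $s\in[0,T]$, each interval of length $1/\varepsilon$ contains at most ℓ of the points $x_i+v_is$. Call an initial state *typical* if its lines are sparse, its speeds are at most ℓ, and $m/2\varepsilon\le L\le2m/\varepsilon$.

The binomial tail bound $(C/\ell)^\ell$, the Gaussian tail of $f_0$ and the exponential tails of L show that a state is atypical with probability smaller than any power of ε.

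**Lemma 1.** *In a controlled motion, let $\mathcal B$ be a sparse family of labels that are free at time 0. Suppose that it contains all but a bounded number of the labels, and define*

$$S(x,v;s,X)=\sum_{i\in\mathcal B}\varphi(|v_i-v|)\big[\mathbf 1(x_i+v_is<X)-\mathbf 1(x_i<x)\big].$$

*Let $j\notin\mathcal B$ have initial position $x_j$ and asymptotic velocity $v_j$. Suppose that j has only pair collisions before a time $s^*\le T$, and is then within distance 2 of a point $X^*$. With $s=\lfloor s^*\rfloor$ and $X=\lfloor X^*\rfloor$,*

$$|x_j+v_js+S(x_j,v_j;s,X)-X|\le C\ell . \tag{S.3}$$

*For fixed $(v_j,s,X)$, the solutions $x_j$ of (S.3) lie in an interval of length $C'\ell$. So do the solutions X for fixed $(x_j,v_j,s)$.*

*Proof.* Up to O(1), the position of j at time $s^*$ is $x_j+v_js^*$ plus its accumulated shifts. Labels outside $\mathcal B$, and labels that take part in an episode, contribute O(1) in total, both to these shifts and to S. Any other label i contributes

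$$\varphi(|v_i-v_j|)\big[\mathbf 1(i\text{ is left of }j\text{ at time }s^*)-\mathbf 1(x_i<x_j)\big].$$

The first indicator equals $\mathbf 1(x_i+v_is<X)$ unless $|x_i+v_is-X|\le K+2\ell+3$. This window is shorter than $1/\varepsilon$, so there are at most ℓ exceptions. Replacing $v_js^*$ by $v_js$ costs at most $2\ell$. This proves (S.3).

If two solutions are a distance d apart, sparseness gives $d\le2C\ell+\ell(1+\varepsilon d)$. Hence $d\le C'\ell$. ∎

We call an integer pair $(s,X)$ a *cell*. Choose k labels, remove them from $\mathcal B$, and condition on $\mathcal B$, on L and on all velocities. The chosen positions are independent and uniform. Each therefore satisfies (S.3) at a given cell with probability at most $C\ell\varepsilon/m$. Summing over at most $m^k$ choices gives

$$\operatorname{Prob}(\text{some }k\text{ labels satisfy (S.3) at a given cell})\lesssim\varepsilon^k . \tag{S.4}$$

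For several cells and disjoint groups of labels, remove all the chosen labels from $\mathcal B$. The bounds then multiply.

There are $O(TL)$ cells in all and $O(L)$ at any one time. Also $TL\varepsilon^3\lesssim p$ and $L\varepsilon^2\lesssim\varepsilon m$. For controlled motions from typical states we obtain two bounds.

- The probability that k disjoint triples meet, each label having had only pair collisions before its meeting, is $\lesssim p^k$.
- At a given time, the expected number of contacts between labels that have had only pair collisions is $\lesssim\varepsilon m$.

Call a motion *tame* if, throughout $[0,T]$, all speeds are at most $2\ell$ and among any $2\ell$ consecutive gaps there is one of size at least

$$\gamma=1/(4\varepsilon\ell).$$

A controlled motion from a typical state is tame. Indeed, an interval of length $1/2\varepsilon$ then contains at most $\ell+O(1)\le2\ell$ particles.

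Now assume only (A). A motion from a typical state is controlled until its first triple contact, which occurs before T with probability $\lesssim p$. Until then the velocities are a permutation of the initial ones, except for particles in contact. Write $f^{(m)}_s$ for the velocity law in the small ring. For $s\le T$,

$$\operatorname{Prob}(\text{not tame})\lesssim p,\qquad \operatorname{Prob}(r_0(s)<1)+\|f_s^{(m)}-f_0\|_1\lesssim\varepsilon+p . \tag{S.5}$$

## S4. Three-body scattering

This section and the next use the hypotheses of Theorem 2.

Let E be the energy of an isolated triple in its centre-of-mass frame, and let $I=\sum(x_j-\bar x)^2$. The potential energy is at most $2[U(r_1)+U(r_2)]$. The virial identity and (R) therefore give $\ddot I\ge cE$. In triple contact, $I\le C$ and $|\dot I|\le C\sqrt E$. At a time s before or after any triple contact, it follows that

$$\text{diameter of the triple}\ge c\sqrt E\,|s|-C . \tag{S.6}$$

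All triple contacts of a trajectory thus lie within a time $C/\sqrt E$. In particular, there is a first entry and a last exit.

An *entry* is a state ξ with $r_1<1$, $r_2=1$ and $v_2>v_3$, or the mirror image of such a state. The Liouville flux through these states is

$$d\bar\omega=(v_2-v_3)\,dr_1\,dv_1\,dv_2\,dv_3 ,$$

together with its mirror image. The measure ω is the restriction of $\bar\omega$ to first entries. Let u be the asymptotic velocities at the entry, and u′ those after the last exit.

For the pair in contact, $dr_1dv_1dv_2=w\,ds\,du_1du_2$, where $s\in[0,t_c(w)]$ is the time since that collision began. Also $v_2-v_3\le C\sqrt E$. By (S.2),

$$\text{the law of }u\text{ under }\bar\omega\text{ has density at most }C\sqrt E . \tag{S.7}$$

Follow a first entry to its last exit, reverse time, and reflect space. This map preserves ω and interchanges the unordered triples u and u′. Since ψ is bounded and energy is conserved, $F(u')\le CF(u)$. These facts and (S.7) give

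$$|Q|\le C(1+|v|)f_0,\qquad \int Q=\int v^2Q=0,\qquad -\int Q\ln f_0=D . \tag{S.8}$$

## S5. The small ring with three-body collisions

**Encounters.** An *encounter* begins when three adjacent particles enter triple contact, unless the same three are already in an encounter. It lasts for a time $\theta=C_1m/\sqrt E$.

Choose $C_1$ so large that the right side of (S.6) exceeds $4K+2$ for $|s|\ge\theta$. Suppose that a triple stays isolated for the time θ, and that afterwards its labels have only pair collisions in a controlled motion. Each label then remains within 2K of its position in the isolated three-body motion. Hence *these three labels cannot meet again*. The same holds backward in time from a first entry.

Put $g=\lceil1/\eta\rceil$. Call a motion *orderly* up to a given time if it starts from a typical state and, up to that time,

(a) at most g encounters have begun;

(b) no particle in an encounter has touched a particle outside it;

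(c) no label has taken part in two encounters.

By energy conservation, speeds in an orderly motion are at most $\sqrt3\,\ell$. Such a motion is therefore controlled and tame.

**A density bound.** Let an orderly motion reach a state z with $N_c$ contacts. All but at most $3g+2N_c$ labels have their initial velocities. The kinetic energy has not increased, because the potential energy is nonnegative and was initially zero. Liouville's theorem and the boundedness of ψ show that the density of orderly motions at z is at most

$$C^{1+N_c}\,\nu(z). \tag{S.9}$$

To apply this at an entry, define a probability law P on entry states as follows.

- The entering triple ξ has law $Z^{-1}F(u)\,d\bar\omega$, where Z normalizes. We call its labels *marked*.
- The other $m-2$ gaps are independent exponentials of mean $1/\varepsilon$.
- The other $m-3$ velocities are independent with law $f_0$.

Let $N_c'$ count the contacts among the other gaps. The total energy is at least $\frac12|u|^2$ plus the kinetic energy of the unmarked particles. The argument for (S.9) therefore shows that encounters with an orderly past and entry state in a set G begin at an expected rate of at most

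$$C\,m\varepsilon^2\;\mathbb E_P\big[C^{N_c'}\mathbf 1_G\big]. \tag{S.10}$$

Let w be the difference of any two components of u. From (S.7) and the independence of the gaps,

$$\mathbb E_P\big[C^{N_c'};N_c'\ge1\big]\lesssim\tau,\qquad \mathbb E_P\,\theta\lesssim m,\qquad \mathbb E_P\min(T,m/|w|)\lesssim m . \tag{S.11}$$

In particular, with P-probability $\lesssim\varepsilon m\lesssim\tau$, one of the two gaps adjacent to the triple is at most $1+4\ell\theta$. Otherwise, as long as speeds are at most $2\ell$, the triple stays isolated for the time θ in both time directions.

Under P the unmarked positions are independent and uniform on an arc, given its length. Except with probability smaller than any power of ε, the state is typical in the sense that the backward unmarked lines are sparse, all asymptotic speeds are at most ℓ, and L is in the stated range. The bound (S.4) holds for unmarked labels.

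**Looking backward from an entry.** Take a typical entry state with $N_c'=0$, and run it backward for as long as the motion is controlled. Suppose that three labels have only pair collisions until they meet, within time T. Lemma 1 places this event inside an event whose P-probability we can bound, according to the number of marked labels.

- *None marked.* The probability is $\lesssim TL\varepsilon^3\lesssim p$.
- *One marked.* For each integer s, the marked label and $\mathcal B$ confine X to $O(\ell)$ values. Two unmarked labels must satisfy (S.3) at that cell. The probability is $\lesssim T\varepsilon^2=\tau$.
- *Two marked.* They start within distance 2 of each other and stay within K of their lines, so $s\le Cm/|w|$. One unmarked label must satisfy (S.3) at one of $O(\ell)$ cells at such a time. By (S.11) the probability is $\lesssim\varepsilon m\lesssim\tau$.

**Probability of disorder.** Consider the first failure of (a), (b) or (c).

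A failure of (a) alone requires $g+1$ disjoint triples to meet. By Sec. S3 this has probability $\lesssim p^{g+1}\le p\tau$.

A failure of (b) requires an entry with an orderly past that has $N_c'\ge1$ or an adjacent gap at most $1+4\ell\theta$. Integrating (S.10) over $[0,T]$ bounds its probability by $\lesssim p\tau$.

Suppose that (c) fails while (b) holds. A label in the new encounter then belonged to an earlier, completed encounter. The three labels of that encounter have had only pair collisions since its last exit. Seen backward from the new entry, they meet at that exit. At least one of them is marked. Not all three are, since they cannot meet again. The backward bounds and (S.10) again give $\lesssim p\tau$.

Together with Sec. S3, this yields

$$\operatorname{Prob}(\text{not orderly up to }T)\lesssim p\tau,\qquad \operatorname{Prob}(\text{two or more encounters})\lesssim p^2 . \tag{S.12}$$

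**The first encounter.** First entries of the ring with $N_c'\ge1$ have total probability $\lesssim p\tau$.

For $N_c'=0$, let $\mathcal A$ be the set of pairs $(s,z)$ such that the backward motion from z has no triple contact during time s and ends without contacts. Such a motion only permutes asymptotic velocities. By Liouville's theorem, the joint law of the time and state of the first encounter is exactly

$$m\varepsilon^2Z\,e^{\varepsilon(m-r_1-r_2)}\,\mathbf 1_{\mathcal A}\;ds\,P(dz) \tag{S.13}$$

on $\{N_c'=0\}$, after summing over the m possible triples. The exponential factor is $1+O(\varepsilon m)$.

We claim that $\mathcal A$ differs from the set where ξ is a first entry of the isolated triple by a set of $ds\otimes P$-measure $\lesssim Tp+m$. Discard the states that are atypical, have $N_c'\ge1$, or have an adjacent gap at most $1+4\ell\theta$. Discard also those whose first backward triple contact within time T involves an unmarked label. The discarded states have probability $\lesssim p$. Two cases remain.

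- If ξ is not a first entry, the marked particles return to triple contact within backward time θ. Thus $(s,z)\notin\mathcal A$ for $s>\theta$, and $\mathbb E_P\theta\lesssim m$.
- If ξ is a first entry, the marked labels cannot meet, so there is no backward triple contact. By (S.4), a contact at backward time s involving an unmarked label has probability $\lesssim\tau$. A contact between two marked labels requires $s\le Cm/|w|$, and by (S.11) these times have mean measure $\lesssim m$.

This proves the claim. Since $m\varepsilon^2(Tp+m)\lesssim p^2$, the law of the time and triple state of the first encounter equals

$$m\varepsilon^2F(u)\,ds\,d\omega \tag{S.14}$$

on $[0,T]$, up to an error $\lesssim p^2$ in total variation.

**The velocity distribution.** Let $|\chi|\le1$ and $s\le T$. In an orderly motion, the change of $\sum_j\chi(v_j)$ up to time s is the sum of $\sum_j[\chi(u_j')-\chi(u_j)]$ over the encounters begun so far. There is an error O(1) for each contact and each unfinished encounter at time s.

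By (S.9), the expected number of contacts is $\lesssim\varepsilon m$. By (S.10) and (S.11), the expected number of unfinished encounters is $\lesssim m^2\varepsilon^2\lesssim\varepsilon m$. By (S.12), encounters after the first contribute $\lesssim p^2$, and motions that are not orderly contribute $\lesssim mp\tau$. By (S.14), the first encounter contributes $m\varepsilon^2s\int\chi Q$, up to an error $\lesssim p^2$.

Divide by m and use $p^2/m\le p\tau$. We obtain

$$\operatorname{Prob}(\text{not tame})\lesssim p\tau,\qquad \operatorname{Prob}(r_0(s)<1)+\|f^{(m)}_s-f_0-\varepsilon^2sQ\|_1\lesssim\varepsilon+p\tau . \tag{S.15}$$

## S6. Passage to the thermodynamic limit

**Lemma 2.** *Let two solutions have the same initial data on a range of consecutive particles, and let one of them be tame there. Divide $[0,T]$ into J steps. Count blocks of $2\ell+1$ particles inward from each end of the range. Suppose that during step k, in both solutions, every particle of the two kth blocks travels a path of length at most $\gamma/4$. Then the solutions agree throughout $[0,T]$ on the particles between the two Jth blocks.*

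*Proof.* Suppose that at the start of step k the solutions agree on the kth blocks and on everything between them. By tameness, each of these blocks contains a gap of size at least γ. During the step, these two gaps stay above $\gamma/2>1$ in both solutions. The particles between them are isolated, so their motions coincide by uniqueness. Induction on k completes the proof. ∎

**Proposition 3.** *Let $Q_*$ be 0 or Q. Suppose that the small ring is tame with probability at least $1-q$. Suppose also that, for all $s\le T$,*

$$\operatorname{Prob}(r_0(s)<1)+\|f_s^{(m)}-f_0-\varepsilon^2sQ_*\|_1\le e .$$

*Then, for all $N\ge1/\varepsilon$ and $s\le T$,*

$$\|f_s-f_0-\varepsilon^2sQ_*\|\lesssim\varepsilon+e+nq .$$

*Proof.* For each integer k, form a small ring $z^k$ from the initial data of the large system with indices $km/8-m/2\le i<km/8+m/2$. Each of these rings has initial law μ. Let δ be the probability that $(r_0,v_0)$ in the large system differs from its value in $z^0$ at some time in $[0,T]$. We bound δ in terms of itself.

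*Energy in fast particles.* By stability, the potential energy is at least $-2B$ times the number of contacts. Energy conservation gives

$$\int v^2f_s\le\int v^2f_0+4B(e+\delta).$$

The hypothesis, the identity $\int v^2Q_*=0$ and the Gaussian tails of $f_0$ and $Q_*$ give

$$\int_{|v|\le\ell}v^2f_s\ge\int v^2f_0-\varepsilon-\ell^2(e+2\delta).$$

Subtracting,

$$\int_{|v|>\ell}v^2f_s\le C\ell^2(\varepsilon+e+\delta). \tag{S.16}$$

*Joining the small rings.* Set

$$\lambda=n\ell^5,\qquad J=\lceil8\lambda T/\gamma\rceil,\qquad R=(2\ell+1)(J+1)\lesssim n^2 .$$

Since $n^2\le\varepsilon^{-1+2\eta}$, we have $R+2m<N/2$ for small ε. The number of small rings centred within $R+m$ of index 0 is $\lesssim n$. They are all tame except with probability $\lesssim nq$.

On that event, apply Lemma 2 to $z^k$ and $z^{k+1}$, using $\lceil8\ell T/\gamma\rceil$ steps. Only $O(n\ell^3)\le m/16$ indices are lost at each end of their common range. The two rings therefore agree for $|i-km/8|\le m/4$.

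Define $\tilde z$ to equal $z^k$ for $km/8\le i<(k+1)m/8$. Then $\tilde z$ also equals $z^k$ on the two neighbouring ranges of this form. Chains of contacts in a tame motion have fewer than $2\ell$ gaps. Hence $\tilde z$ is a tame solution of the equations of motion for $|i|\le R$.

*Comparison with the large system.* Apply Lemma 2, with J equal steps, to $\tilde z$ and the large system. Its path condition holds for $\tilde z$. In the large system, the path length of a particle during one step is at most

$$\frac{\gamma}{8}+\frac1\lambda\int_{\text{step}}v^2\,\mathbf 1(|v|>\lambda)\,ds .$$

Each step involves only $2(2\ell+1)$ particles, with indices fixed in advance. By Markov's inequality and (S.16), the path condition fails at some step with probability at most

$$C\ell\,\frac{T}{\gamma\lambda}\,\ell^2(\varepsilon+e+\delta)\le\frac{C}{\ell}\,(\varepsilon+e+\delta).$$

For small ε, the term in δ can be absorbed on the left of the resulting bound for δ. Thus $\delta\lesssim\varepsilon+e+nq$.

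This proves the assertion in the unweighted norm. The weight $1+v^2$ costs a factor $1+\ell^2$ on $|v|\le\ell$, and (S.16) controls the rest. ∎

Eq. (S.5) and Proposition 3 give the error $\varepsilon+np=\varepsilon+\varepsilon^4T^3$. Eq. (S.15) and Proposition 3 give the error $\varepsilon+np\tau=\varepsilon+\varepsilon^6T^4$. Since $T=\max(t,1/\varepsilon)$, these are the bounds on $f_t$ in Eqs. (3) and (6).

## S7. Evaluation of the H-function

For bin masses $P_k$ we have $H_\Delta=-\sum_kP_k\ln(P_k/\Delta)$. Let $x,y\in[0,1]$ and $d=|x-y|$. For any $\alpha>0$,

$$|x\ln x-y\ln y|\le d\,[1+\ln(1/d)]\le d\,[1+\ln(1/\alpha)]+\alpha .$$

Use $\alpha=\varepsilon\Delta e^{-v_k^2}$ in the bin with centre $v_k$, and sum over k. This gives

$$|H_\Delta[f]-H_\Delta[f']|\lesssim\|f-f'\|+\varepsilon . \tag{S.17}$$

Taking $f=f_t$ and $f'=f_0$ completes the proof of Theorem 1.

For Theorem 2, take $f'=f_0+\varepsilon^2tQ\,\mathbf 1(|v|\le\ell)$. By (S.8), $f'\ge f_0/2$. Let $f_0^\Delta$ be the bin average of $f_0$. Taylor expansion and (S.8) give

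$$H_\Delta[f']-H_\Delta[f_0]=\varepsilon^2tD_\Delta+O(\tau^2+\varepsilon),\qquad D_\Delta=-\int Q\ln f_0^\Delta .$$

Since $\tau^2\le\varepsilon$, Eq. (6) follows from (S.17). As $\Delta\to0$, $f_0^\Delta\to f_0$ almost everywhere, and $|\ln f_0^\Delta|\le C(1+v^2)$. Dominated convergence gives $D_\Delta\to D$.

For the unbinned function, write $\mathcal K$ for relative entropy. Then

$$H(t)-H(0)=\int(f_0-f_t)\ln f_0-\mathcal K(f_t\,|\,f_0). \tag{S.18}$$

The upper bound in Eq. (7) follows from $\mathcal K\ge0$, (S.8) and Eq. (6).

For the lower bound, let $\mu_t$ be the N-particle law at time t, and let ν be the N-particle product law defined as in Sec. S1. Superadditivity of relative entropy, Liouville's theorem and conservation of L give

$$N\mathcal K(f_t\,|\,f_0)\le\mathcal K(\mu_t\,|\,\nu)=\varepsilon N+N\int(f_0-f_t)\ln f_0 .$$

Substituting into (S.18) gives $H(t)-H(0)\ge-\varepsilon$.

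## S8. Strict positivity of the entropy production

We first exhibit collisions that change the set of velocities. Start three particles with velocities $(1,0,\tfrac14)$ and gaps

$$r_1=1,\qquad r_2=1+\tfrac14t_c(1)-y,$$

where $y\ge0$ is small. Backward in time only particles 2 and 3 collide, so the incoming set is $u=\{0,\frac14,1\}$.

In an isolated collision with particle 1, particle 2 advances by $t_c(1)/2$, and $r_2$ is concave in time. For $y=0$, the contact 2–3 therefore begins exactly when the contact 1–2 ends. The final velocities are $(0,\frac14,1)$.

For small $y>0$, the contact 2–3 begins slightly earlier. During the overlap, $\dot r_1>0$ and particles 1 and 3 do not interact. Hence

$$\frac{d}{ds}\big[\dot r_1^2+4U(r_1)\big]=2\dot r_1U'(r_2)<0 .$$

Each remaining value of $r_1$ is thus crossed more slowly than in the isolated collision. The impulse $\int U'(r_1)\,dr_1/\dot r_1$ on particle 1 is strictly more negative, so particle 1 leaves with $v_1<0$. The velocity of the leftmost particle can never increase. Therefore $u'(y)\ne u$.

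At a fixed later time, all these trajectories are free, with strictly increasing velocities. So u′ depends continuously on the initial state near this family. As y varies, $u'(y)$ covers a nontrivial arc of the circle fixed by momentum and energy. For small $y>0$, the entry is a transversal first entry, and so are all nearby entries.

Now suppose that $D=0$. By Eq. (5), $\sum\psi(u_j)=\sum\psi(u_j')$ for ω-almost every entry. The measure ω is Galilean invariant. Fubini's theorem therefore gives, for almost every entry,

$$\sum_j\psi(u_j+V)=\sum_j\psi(u_j'+V)\quad\text{for almost every }V .$$

Translations are continuous in $L^1_{\rm loc}$, so this identity holds for each of the trajectories constructed above.

Take its Fourier transform in V. Every k in the support of the tempered distribution $\hat\psi$ must make $\sum_je^{iku_j'}$ constant along the arc. Parametrize the circle by $u_j'=\bar u+R_0\cos(\vartheta+2\pi j/3)$, with $R_0>0$. Then

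$$\sum_je^{iku_j'}=3e^{ik\bar u}\sum_{l\in\mathbb Z}i^{3l}J_{3l}(kR_0)\,e^{3il\vartheta}.$$

This function is analytic in ϑ. For $k\ne0$ it is not constant, because the Bessel function $J_{3l}(kR_0)$ is nonzero for large l. It therefore cannot be constant on any arc.

Thus $\hat\psi$ is supported at $k=0$, and ψ is a polynomial. Being bounded, it is constant, so $f_0$ is Maxwellian. This completes the proof of Theorem 2. ∎
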